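\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage,hyperref,enumitem}
\setlist{nosep}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bE}{{\mathbb{E}}}
\newcommand{\bP}{{\mathbb{P}}}
\newcommand{\bQ}{{\mathbb{Q}}}
\newcommand{\bR}{{\mathbb{R}}}
\newcommand{\bT}{{\mathbb{T}}}
\newcommand{\bZ}{{\mathbb{Z}}}
\newcommand{\cB}{{\mathcal{B}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cM}{{\mathcal{M}}}
\newcommand{\cN}{{\mathcal{N}}}
\newcommand{\cZ}{{\mathcal{Z}}}
\newcommand{\bU}{{\bar{U}}}
\newcommand{\tT}{{\tilde{T}}}
\newcommand{\eps}{{\varepsilon}}

\title{A strong invariance principle for coupled map lattices,
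and application to KPZ statistics of Lyapunov vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Let $T$ be a chain of smooth, strongly coupled expanding circle maps, at distance
  $\beta$ from a linear one. We regard the derivative $DT^n(x)$ as a random matrix,
  the only randomness being the initial condition $x$.

  We show that on time scale $\beta^{-4}$ and space scale $\beta^{-2}$ this matrix can
  be coupled with the propagator of the multiplicative stochastic heat equation.
  The error is polynomially small, uniformly in all entries, outside an event of
  superpolynomially small probability. The law of $x$ may be the Lebesgue measure
  or the absolutely continuous invariant measure.

  As a consequence, in the limit of weak nonlinearity we prove for these systems the
  prediction of Pikovsky, Kurths and Politi that perturbations of space-time chaos have
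  Kardar-Parisi-Zhang statistics. The leading Lyapunov vector converges to the
  exponential of a Brownian bridge, the top Lyapunov exponent has an explicit
  finite size correction, and a localized perturbation has Tracy-Widom
  fluctuations with growth exponent $1/3$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $T$ be a chaotic map, started at a random point $x$. In many cases the Birkhoff sums
of $T$ can be coupled with a Brownian motion so that the two stay close. This is the
almost sure invariance principle, see \cite{MN05,CDKM20}. Korepanov~\cite{K18} proved that for
nonuniformly expanding maps it makes no difference whether $x$ is drawn from the
Lebesgue measure or from the absolutely continuous invariant probability measure (a.c.i.p.).

For an expanding circle map, $\log |DT^n|$ is a Birkhoff sum. So the growth of a small
perturbation of $x$ is described by a geometric Brownian motion.

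We ask what takes the place of the geometric Brownian motion when $T$ is
\emph{spatially extended}, that is, a long chain of interacting chaotic maps. Then $DT^n$ is a product
of large noncommuting matrices, and a perturbation $u_n = DT^n(x) u_0$ is a function of space.

Physicists have an answer. Pikovsky and Kurths~\cite{PK94} and
Pikovsky and Politi~\cite{PP98} predicted that $\log |u_n|$ behaves as a solution of
the Kardar-Parisi-Zhang (KPZ) equation~\cite{KPZ86}. Equivalently, $u_n$ behaves as a solution of the
\emph{stochastic heat equation}
\begin{equation}
  \label{eq:she}
  \partial_t \cZ = \tfrac{\nu}{2} \, \partial_y^2 \cZ + \sigma \cZ \, \dot{W},
\end{equation}
where $\dot W$ is a space-time white noise. This is the standard explanation of the
localization of Lyapunov vectors, and it has extensive numerical support \cite{PP98,PLP13,FT21}.
As far as we know, it has not been proved in any form for a smooth deterministic system.

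Our main result, Theorem~\ref{thm:main}, couples $DT^n$ with the propagator
of~\eqref{eq:she}. It applies to a class of lattices with a general smooth nonlinearity
of small size $\beta$. Here is what it gives in one example.

\begin{theorem}
  \label{thm:intro}
  Let $f(x) = x + \frac{\beta}{2\pi} \sin 2 \pi x$ and
  $(Tx)_i = f(x_{i-1}) + 4 f(x_i) + f(x_{i+1}) \bmod 1$.
  There is $\lambda = \lambda(\beta)$ such that the following holds as $\beta \to 0$.
  \begin{enumerate}[label=(\alph*)]
    \item On a ring of $N = L\beta^{-2}$ sites, with $L$ fixed, let $(e_i)$ be the leading Lyapunov vector
      for the a.c.i.p. Then $y \mapsto \log (e_{\lfloor y/\beta^2 \rfloor} / e_0)$ converges in distribution
      to $\sqrt{3/2}$ times a Brownian bridge on $[0,L]$. The top Lyapunov exponent is
      \[
        \lambda - \frac{\beta^2}{4N} - \frac{\beta^4}{32} + o(\beta^4).
      \]
    \item On the infinite lattice with the Lebesgue measure, if $\beta^4 n \to \infty$ and
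      $n \leq \beta^{-4-1/600}$, then
      \[
        \Bigl( \frac{3 \beta^4 n}{8} \Bigr)^{-1/3}
        \Bigl[ \log \Bigl( \beta^{-2} \frac{\partial (T^n x)_0}{\partial x_0} \Bigr)
        - \lambda n + \frac{\beta^4 n}{32} \Bigr]
      \]
      converges in distribution to the GUE Tracy-Widom law.
  \end{enumerate}
\end{theorem}

\begin{remark}
  The rigorous theory of coupled map lattices \cite{BS88,BK96,KL06} provides invariant measures and
  space-time mixing, mostly at weak coupling. It also provides Gaussian limit theorems for Birkhoff
  sums~\cite{BGK07}. The closest results to ours concern stochastic models:
  \begin{itemize}
    \item Bertini and Giacomin~\cite{BG97}: convergence to~\eqref{eq:she} for weakly asymmetric exclusion.
    \item Alberts, Khanin and Quastel~\cite{AKQ14}: the same for directed polymers in a weak
      independent environment. Krishnan and Quastel~\cite{KQ18} obtain the Tracy-Widom law for such
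      polymers on longer time scales.
    \item Hairer and Shen~\cite{HS17}: the KPZ equation driven by a mixing non-Gaussian field.
    \item Parekh~\cite{P25}: convergence to~\eqref{eq:she} for polymers in an environment which is
      strongly mixing in space and time.
  \end{itemize}
  The entries of $DT^n$ are polymer partition functions too, with the orbit of $x$ as the environment.
  But one time slice of this environment determines all later ones, and its law depends on $\beta$.
  Also, a Lyapunov exponent is an expectation in the limit of infinite time, which
  convergence in distribution does not control. This is one reason for proving a strong approximation.
\end{remark}

\begin{remark}
  Our results are of \emph{weak universality} type: the nonlinearity tends to zero as the
  scale of observation grows. We do not prove the prediction at a fixed $\beta$.
  We also use that $DT$ has nonnegative entries.
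\end{remark}

\begin{remark}
  Three ideas in the proof are borrowed. Orbits of linear lattice maps are coded by bounded
  integer arrays as in Lind and Schmidt~\cite{LS99}. A high temperature Gibbs measure is
  written as a function of independent variables by coupling from the past, as in
  van den Berg and Steif~\cite{BS99}. White noise is built by coupling block sums with Gaussian
  variables, as in Joseph~\cite{J17}.
\end{remark}

Section~\ref{sec:setup} describes the class of lattices and states the main theorem.
Section~\ref{sec:app} derives the KPZ statistics from it, including Theorem~\ref{thm:intro}.
The main theorem is proved in Section~\ref{sec:proof}.
Known facts about~\eqref{eq:she} are collected in Appendix~\ref{app:she}.

\section{Setup and results}
\label{sec:setup}

\subsection{Coupled map lattices}

Let $\bT = \bR/\bZ$ and $\bZ_N = \bZ/N\bZ$. We allow $N = \infty$, meaning $\bZ_N = \bZ$.
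Fix $r \geq 1$ and:
\begin{itemize}
  \item integers $M_k = M_{-k} \geq 1$, $|k| \leq r$, with $M_0 - \sum_{k \neq 0} M_k \geq 2$,
  \item a $C^2$ function $g \colon \bT^{2r+1} \to \bR$ with
    $g(x_{-r}, \ldots, x_r) = g(x_r, \ldots, x_{-r})$.
\end{itemize}
For small $\beta \geq 0$ define $T = T_\beta \colon \bT^{\bZ_N} \to \bT^{\bZ_N}$,
\[
  (Tx)_i = \sum_{|k| \leq r} M_k x_{i+k} + \beta g(x_{i-r}, \ldots, x_{i+r}) \mod 1 .
\]
The integers $M_k$ are the degrees of the local rule in its arguments. Every smooth local rule with
positive partial derivatives has $M_k \geq 1$.

Denote
\[
  \Lambda = \sum_k M_k, \qquad P(k) = \frac{M_k}{\Lambda}, \qquad \nu = \sum_k k^2 P(k), \qquad
  \varphi_i(x) = \frac{1}{\Lambda} \sum_k (\partial_k g)(x_{i-r}, \ldots, x_{i+r}).
\]
With integrals over the product Lebesgue measure on $\bT^\bZ$, let
\begin{equation}
  \label{eq:sigma}
  \sigma^2 = \sum_{i \in \bZ} \int \varphi_0 \, \varphi_i
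  + 2 \sum_{t \geq 1} \sum_{i \in \bZ} \int \varphi_0 \; \varphi_i \circ T_0^t .
\end{equation}
Since $\int \varphi_0 = 0$, the terms with $|i| > r(t+2)$ vanish. The others are $O(2^{-t})$. Indeed, they
can be computed on a large ring, where the inverse branches of $T_0$ contract the supremum metric
by a factor $2$. We assume that $\sigma > 0$.

Fix $B \geq 10$, as large as we wish.

\begin{definition}
  \label{defn:adm}
  A pair $(N, \rho)$, where $\rho$ is a probability measure on $\bT^{\bZ_N}$, is \emph{admissible} if either
  \begin{itemize}
    \item $B^{-1} \beta^{-2} \leq N \leq \beta^{-B}$, and $\rho$ has a density $h$ such that $\log h$ is
      $\beta^{-B}$-Lipschitz in the supremum metric, or
    \item $N = \infty$ and $\rho$ is the product Lebesgue measure.
  \end{itemize}
\end{definition}

For finite $N$ and small $\beta$, the inverse branches of $T$ contract by a factor $3/2$, and
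$\log \det DT$ is $C \beta N$-Lipschitz (see Subsection~\ref{sec:coding}). So $T$ has a unique
a.c.i.p.\ $\mu$. By the usual distortion estimate, the logarithm of its density is $C\beta N$-Lipschitz.
Thus for $N$ in the above range both $\mu$ and the Lebesgue measure are admissible.

Constants $C$ may depend on $(M_k)$, $g$, $B$ and on exponents such as $q$ and $\eps$ below.
They never depend on $\beta$, $N$ or $\rho$, and $\beta$ is always sufficiently small.
A quantity is \emph{negligible} if it is $O(\beta^A)$ for every $A$.
An event is negligible if its probability is.

\subsection{Coupling with the stochastic heat equation}

Let $L = \beta^2 N$, and let $d$ be the distance on $\bR/L\bZ$ (on $\bR$, if $L = \infty$).
Let $\cZ_{t,s}(y,y')$ be the propagator of the It\^o equation~\eqref{eq:she} on this space,
i.e.\ the solution at $(t,y)$ which starts from $\delta_{y'}$ at time $s$.

Given $\lambda \in \bR$ and integers $0 \leq s < n$, define the rescaled derivative
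\[
  X_{n,s}(y,y') = \beta^{-2} e^{-\lambda(n-s)}
  \bigl[ DT^{n-s}(T^s x) \bigr]_{\lfloor y/\beta^2 \rfloor, \lfloor y'/\beta^2 \rfloor} .
\]
We identify kernels with integral operators. By the chain rule, $X_{n,s} = X_{n,k} X_{k,s}$.

\begin{theorem}
  \label{thm:main}
  There is $\lambda = \log \Lambda + O(\beta)$, depending only on $(M_k)$, $g$ and $\beta$,
  with the following property. Let $(N,\rho)$ be admissible. Then a point $x$ with law $\rho$
  and a white noise can be defined on one probability space so that outside a negligible event,
  \[
    \bigl| X_{n,s}(y,y') - \cZ_{\beta^4 n, \beta^4 s}(y,y') \bigr|
    \leq \beta^{1/300} e^{-B d(y,y')}
  \]
  for all $0 \leq s < n \leq \beta^{-B}$ with $B^{-1} \leq \beta^4 (n-s) \leq B$, and all $y, y'$
  (with $|y| \leq \beta^{-B}$, if $N = \infty$).
\end{theorem}

\begin{remark}
  It matters in applications that $\lambda$ does not depend on $N$ or $\rho$.
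  We have not tried to optimize the exponent $1/300$.
\end{remark}

\section{Applications}
\label{sec:app}

We refer to the facts in Appendix~\ref{app:she} as \ref{F:basic}--\ref{F:line}.

\subsection{Lyapunov vector and Lyapunov exponent}

Let $N < \infty$. The matrices $DT$ are nonnegative and $DT^N$ is strictly positive.
Hence, see~\cite{R79}, on the natural extension of $(T,\mu)$ there is a unique invariant field of
positive directions. Let $e = (e_i)$ be its representative with $|e|_1 = 1$.
This is the \emph{leading Lyapunov vector}. The top Lyapunov exponent $\chi_N$ satisfies
$n \chi_N = \bE \log |DT^n e|_1$ for every $n$.

\begin{theorem}
  \label{thm:ring}
  Fix $L > 0$, set $\beta = \sqrt{L/N}$ and let $N \to \infty$.
  \begin{enumerate}[label=(\alph*)]
    \item (Long times) In the coupling of Theorem~\ref{thm:main}, outside a negligible event,
      \[
        \sup_{y,y'} \bigl| \log X_{n,0}(y,y') - \log \cZ_{\beta^4 n, 0}(y,y') \bigr|
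        \leq \beta^{1/400} \cdot \beta^4 n
        \qquad \text{for all } \beta^{-4} \leq n \leq \beta^{-B}.
      \]
    \item (Lyapunov vector) The process $y \mapsto \log (e_{\lfloor y/\beta^2 \rfloor}/e_0)$ converges in
      distribution, in the uniform norm, to $\sigma \nu^{-1/2}$ times a standard Brownian bridge on $[0,L]$.
    \item (Lyapunov exponent)
      \[
        \chi_N = \lambda - \frac{\sigma^2 \beta^2}{2N} - \frac{\sigma^4 \beta^4}{24 \nu} + o(\beta^4).
      \]
  \end{enumerate}
\end{theorem}

\begin{proof}
  We take $B \geq 1/L$. Split $[0,n]$ into at most $\beta^4 n$ intervals with integer endpoints and lengths in
  $[\beta^{-4}, 3\beta^{-4}]$. There are polynomially many such intervals in $[0,\beta^{-B}]$.
  By \ref{F:neg} and Markov's inequality, outside a negligible event the propagators $\cZ$ over all of them
  are at least $\beta^{1/2000}$. Then by Theorem~\ref{thm:main},
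  $|\log X - \log \cZ| \leq \beta^{1/400}$ for each interval. Such bounds add up under composition
  of positive kernels. This proves (a).

  Now let $\rho = \mu$, $n = \lfloor \beta^{-4-1/500} \rfloor$ and $t = \beta^4 n$. Then $t \to \infty$,
  while the error in (a) tends to zero.

  The Lyapunov vector at time $n$ has the law of $e$, and it is a positive combination of
  the columns of $DT^n(x)$. By (a), up to a constant multiple and a uniform factor $1+o(1)$,
  it equals $\int \cZ_{t,0}(\cdot,y') \, \pi(dy')$ for some random probability measure $\pi$.
  The convergence in \ref{F:circle} is uniform in $\pi$, so (b) follows.

  The column sums of $DT^n$ are $e^{\lambda n} \int X_{n,0}(y,y') \, dy$. So outside a negligible event,
  \[
    \log (L \inf \cZ_{t,0}) - o(1)
    \leq \log |DT^n e|_1 - \lambda n
    \leq \log (L \sup \cZ_{t,0}) + o(1).
  \]
  The middle term is always $O(n)$. The outer terms are $O(t)$ in $L^2$, by \ref{F:reg} and \ref{F:neg}.
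  Hence the exceptional event contributes a negligible amount to expectations. By \ref{F:circle},
  \[
    \frac{\chi_N - \lambda}{\beta^4} = \frac{n (\chi_N - \lambda)}{t}
    \to - \frac{\sigma^2}{2L} - \frac{\sigma^4}{24 \nu},
  \]
  which is (c).
\end{proof}

\begin{remark}
  Part (a) also transfers the central limit theorem of~\cite{GK21} to the finite time Lyapunov exponent.
  If $\beta^4 n \to \infty$ and $n \leq \beta^{-4-1/500}$, then $\log \|DT^n\|_{\ell^1}$ is asymptotically
  normal with variance $\Sigma_L^2 \beta^4 n$. By~\cite{DGK23}, $\Sigma_L^2$ is of order $L^{-1/2}$ for large $L$.
  This is the scaling with system size found numerically in~\cite{PLP13}.
\end{remark}

\subsection{Tracy-Widom fluctuations}

Let $N = \infty$ and let $\rho$ be the Lebesgue measure. Theorem~\ref{thm:main} shows at once that
$\log X_{\lfloor t\beta^{-4} \rfloor,0}(y,0)$ converges in distribution, locally uniformly in $t > 0$ and $y$,
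to $\log \cZ_{t,0}(y,0)$. This is the narrow wedge solution of the KPZ equation.

To see the KPZ exponents we let $t \to \infty$. Then $\cZ_{t,0}$ is exponentially small in $t$,
so we need to control relative errors.

\begin{theorem}
  \label{thm:tw}
  Suppose that $\beta \to 0$, $\beta^4 n \to \infty$ and $n \leq \beta^{-4-1/600}$. If $B$ is large enough,
  then $X_{n,0}(0,0) / \cZ_{\beta^4 n,0}(0,0) \to 1$ in probability. Consequently, with
  $\vartheta = \sigma^4 \beta^4 n / \nu$,
  \[
    \Bigl( \frac{\vartheta}{2} \Bigr)^{-1/3}
    \Bigl[ \log \Bigl( \beta^{-2} \frac{\partial (T^n x)_0}{\partial x_0} \Bigr)
    - \lambda n + \frac{\vartheta}{24} \Bigr]
  \]
  converges in distribution to the GUE Tracy-Widom law.
\end{theorem}

\begin{proof}
  The second claim follows from the first and \ref{F:line}. Let $c = 1/300$, $\eps = c/40$ and $t = \beta^4 n$.
  Split $[0,n]$ into $m \leq t \leq \beta^{-c/2}$ intervals as in the previous proof, and let $X_k$ and $\cZ_k$
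  be the kernels over the $k$-th interval. Let $I = [-\beta^{-4}, \beta^{-4}]$.
  We measure all errors against one positive solution of~\eqref{eq:she}.

  \emph{The reference solution.} Fix $\theta > \frac{1+\sigma^2}{2\nu} + \frac{\sigma^4}{24\nu}$.
  Let $\cB$ be an independent two-sided Brownian motion with variance $\sigma^2/\nu$ per unit length. Set
  \[
    u_0(y) = e^{\cB(y) - 2\theta|y|}, \qquad u_0^\pm(y) = e^{\cB(y) \pm 2\theta y}, \qquad
    u_k = \cZ_k u_{k-1}, \qquad u_k^\pm = \cZ_k u_{k-1}^\pm .
  \]
  The ratio $u_0/u_0^+$ is nonincreasing and $u_0/u_0^-$ is nondecreasing. By total positivity,
  see \ref{F:line}, this remains true for all $k$. So the increments of $\log u_k$ lie between those of
  $\log u_k^-$ and $\log u_k^+$, which are Brownian with drifts $-2\theta$ and $2\theta$.

  We have $\bP(\sup_y (|\cB(y)| - a|y|) > b) \leq 4 e^{-2ab\nu/\sigma^2}$. Take a union bound over $k$ and
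  the integer points of $I$. This gives a constant $a \geq 1$ such that with probability tending to one,
  \begin{equation}
    \label{eq:ureg}
    |\log u_k(y') - \log u_k(y)| \leq \eps \log (1/\beta) + a |y-y'|
  \end{equation}
  for all $0 \leq k \leq m$, $y \in I$ and $y' \in \bR$.

  \emph{Propagation of errors.} Take $B \geq 2a$. By Theorem~\ref{thm:main}, \ref{F:reg} and \ref{F:neg},
  outside a negligible event, for all $k$ and $y \in I$,
  \[
    |X_k - \cZ_k|(y,y') \leq \beta^c e^{-2a|y-y'|}, \qquad
    \beta^\eps 1_{|y-y'| \leq 1} \leq \cZ_k(y,y') \leq \beta^{-\eps} e^{-2a|y-y'|} .
  \]
  Together with~\eqref{eq:ureg}, this gives, on $I$,
  \[
    u_k \geq \beta^{3\eps} u_{k-1}, \qquad
    u_1(y) \geq \beta^{4\eps} e^{-a|y|}, \qquad
    |X_k - \cZ_k| \, u_{k-1} \leq \beta^{c-5\eps} u_k .
  \]
  Let $v_k = (X_k \cdots X_1)(\cdot,0)$. It is supported in $I$, because $T$ has finite range.
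  Let $w_1 = 1_I \cZ_1(\cdot,0)$ and $w_k = 1_I \cZ_k w_{k-1}$. Then $w_k \leq \beta^{-5\eps} u_k$
  and $|v_1 - w_1| \leq \beta^{c-4\eps} u_1$. On $I$,
  \[
    v_k - w_k = X_k (v_{k-1} - w_{k-1}) + (X_k - \cZ_k) w_{k-1}
    \quad \text{and} \quad
    X_k u_{k-1} \leq (1+\beta^{c-5\eps}) u_k .
  \]
  By induction, $|v_m - w_m| \leq C m \beta^{c-10\eps} u_m \leq C \beta^{c/4} u_m$.

  The difference $\cZ_{t,0}(0,0) - w_m(0)$ is nonnegative. Its expectation is at most
  $C e^{-\beta^{-7}/C}$, by the Gaussian bound on the heat kernel. Also $\cZ_{t,0}(0,0) \geq e^{-Ct}$
  with probability tending to one, by \ref{F:line}. Since $v_m(0) = X_{n,0}(0,0)$, it remains to show that
  \begin{equation}
    \label{eq:tight}
    \frac{u_m(0)}{\cZ_{t,0}(0,0)} = \int \frac{\cZ_{t,0}(0,y)}{\cZ_{t,0}(0,0)} \, u_0(y) \, dy
    \qquad \text{is tight.}
  \end{equation}

  \emph{Proof of~\eqref{eq:tight}.} By symmetry, consider only $y > 0$. With an independent copy $\cB'$ of $\cB$,
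  let $\psi(y) = \int e^{\cB'(y') + \theta y'} \cZ_{t,0}(y',y) \, dy'$. Let $\psi_+$ and $\psi_-$ be the
  contributions of $y' > 0$ and $y' < 0$. By the choice of $\theta$, we have $\bE \psi_-(0) \leq 1$.

  For $y = 0$ and $y' \in [t,t+1]$, the logarithm of the integrand divided by $t$ converges in probability to
  $\theta - \frac{1}{2\nu} - \frac{\sigma^4}{24\nu} > 0$. By \ref{F:line}, the rate does not depend on $y'$.
  So by Fubini's theorem $\psi_+(0) \to \infty$ in probability.
  Thus, by total positivity, with probability tending to one,
  \[
    \frac{\cZ_{t,0}(0,y)}{\cZ_{t,0}(0,0)} \leq \frac{\psi_+(y)}{\psi_+(0)} \leq \frac{2\psi(y)}{\psi(0)}
    \qquad \text{for all } y > 0 .
  \]
  By time reversal and \ref{F:line}, $\log (\psi(y)/\psi(0))$ is a Brownian motion with drift $\theta$.
  Since $\log u_0$ has drift $-2\theta$ on $y>0$, we obtain~\eqref{eq:tight}.
\end{proof}

\subsection{An example}

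\begin{proof}[Proof of Theorem~\ref{thm:intro}]
  Here $(M_{-1},M_0,M_1) = (1,4,1)$, so $\nu = 1/3$, and $\varphi_i = \sum_k P(k) \cos 2\pi x_{i+k}$.
  For $t \geq 1$, each $(T_0^t x)_i$ involves several coordinates of $x$. So $\cos 2\pi (T_0^t x)_i$ is orthogonal
  to every $\cos 2\pi x_j$. Only the first sum in~\eqref{eq:sigma} survives, and $\sigma^2 = 1/2$.
  Now apply Theorems~\ref{thm:ring} and~\ref{thm:tw}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

\subsection{Outline of the proof}

There are four stages.
\begin{enumerate}[label=(\alph*)]
  \item We write the orbit of $x$, up to a negligible error, as a function of independent
    variables with a polylogarithmic range (Subsection~\ref{sec:coding}).
  \item We show that the mean of the matrix product is $e^{\lambda n}$ times an approximate random walk
    kernel (Subsection~\ref{sec:mean}). We need $\lambda$ with precision better than $\beta^4$.
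    It is defined exactly by a renewal equation, so no expansion in $\beta$ is required.
  \item We reveal the independent variables one at a time. The resulting martingale is close to the
    stochastic integral in the mild form of~\eqref{eq:she}. This proves the approximation for
    slowly varying initial vectors (Subsections~\ref{sec:infl}--\ref{sec:smooth}).
  \item We pass to single matrix entries, using that the noise has little effect on
    times much shorter than $\beta^{-4}$ (Subsection~\ref{sec:end}).
\end{enumerate}

Let $K = \lceil \log^2 (1/\beta) \rceil$ and $R = 3K^2$. We write $a \prec b$ if $a \leq C R^C b$.
Points $z = (i,t)$ of $\bZ_N \times \bZ$ are called \emph{sites}, with the supremum distance.
The sites with a given $t$ form a \emph{row}. We write $\|\cdot\|_q$ for the $L^q$ norm of a random variable,
always with $q \geq 4$, and $|\cdot|_1$, $|\cdot|_2$, $|\cdot|_\infty$ for norms of sequences.
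For martingale differences $\Delta_k$, Burkholder's inequality gives
\begin{equation}
  \label{eq:burk}
  \Bigl\| \sum\nolimits_k \Delta_k \Bigr\|_q^2 \leq C \sum\nolimits_k \|\Delta_k\|_q^2 .
\end{equation}

We identify $P$ with a convolution operator. Let $p_t$ be the heat kernel on $\bR/N\bZ$ with
variance $\nu t$, and let $H_n = (n+1)^{-1/2} + N^{-1}$. By the local limit theorem, for $n \geq 1$,
\begin{equation}
  \label{eq:llt}
  |P^n|_\infty \leq C H_n, \qquad |P^n - p_n|_1 \leq C n^{-1/2}, \qquad
  |P^n(\cdot + k) - P^n|_1 \leq C |k| n^{-1/2} .
\end{equation}
Since $N \geq B^{-1}\beta^{-2}$, we have $\beta^2 \sum_{n \leq B\beta^{-4}} H_n \leq C$.

\subsection{Coding by independent variables}
\label{sec:coding}

\begin{definition}
  \label{defn:env}
  A \emph{local environment} is a sequence of random matrices
  \[
    A_t(i,j) = P(j-i) \bigl( 1 + \beta b_t(i,j) \bigr), \qquad |b_t(i,j)| \leq C, \qquad t \in \bZ,
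  \]
  built from independent identically distributed variables $(\omega_z)$, indexed by sites, by a local rule.
  Namely, $b_t(i,\cdot)$ is a function of the $\omega_z$ within distance $R$ of $(i,t)$. The rule does not
  depend on $N$, and it commutes with translations and with the reflection $i \mapsto -i$. We denote
  \[
    \xi_{(i,t)} = \sum\nolimits_j P(j-i) \bigl( b_t(i,j) - \bE \, b_t(i,j) \bigr).
  \]
\end{definition}

\begin{proposition}
  \label{prop:coding}
  There is a local environment, depending only on $(M_k)$, $g$ and $\beta$, such that:
  \begin{enumerate}[label=(\alph*)]
    \item If $(N,\rho)$ is admissible, then the environment can be coupled with $x \sim \rho$ so that
      outside a negligible event,
      \[
        \Lambda^{-(n-s)} \bigl[ DT^{n-s}(T^s x) \bigr]_{ij}
        = \bigl( 1 + O(\beta R) \bigr) (A_{n-1} \cdots A_s)(i,j)
      \]
      for all $0 \leq s < n \leq \beta^{-B}$ and all $i,j$ (with $|i| \leq 2\beta^{-B-2}$, if $N = \infty$).
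    \item $\bigl| \sum_z \bE \, \xi_0 \xi_z - \sigma^2 \bigr| \prec \beta$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  If $N = \infty$, both sides in (a) involve only coordinates within $C\beta^{-B-2}$ of the origin.
  So this case follows from the case $N = \lceil \beta^{-B-3} \rceil$, with $B+4$ in place of $B$.
  Let $N < \infty$. We view sequences on $\bZ_N$ as periodic sequences on $\bZ$.

  \emph{Step 1: inverse branches.} Lift $T$ to $\tT x = Mx + \beta G(x)$ on $\ell^\infty(\bZ)$, where $M$ is
  the convolution with $(M_k)$ and $G(x)_i = g(x_{i-r},\ldots,x_{i+r})$. By diagonal dominance and the contraction
  principle, $\tT$ is a bijection. Let $|x|_{(i)} = \sup_j e^{-\theta|j-i|} |x_j|$. For a small fixed $\theta > 0$,
  \[
    |\tT x - \tT x'|_{(i)} \geq \bigl( M_0 - e^{\theta r}(M_0 - 2) - C\beta \bigr) |x - x'|_{(i)}
    \geq \tfrac32 |x-x'|_{(i)} .
  \]
  So $\tT^{-1}$ and $M^{-1}$ contract all these norms, and the supremum norm, by a factor $3/2$.

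  For an array $m = (m_z)$ with entries in $\{0,\ldots,K\}$, the equation
  \begin{equation}
    \label{eq:back}
    \tilde x(t) = \tT^{-1} \bigl( \tilde x(t+1) + m_{(\cdot,t)} \bigr)
  \end{equation}
  has a unique bounded solution, and it is $O(K)$. For $z = (i,t)$ let $\Box_z = [i-K,i+K] \times [t,t+K]$.
  Let $\Phi_z(m) \in \ell^\infty(\bZ)$ be the solution at time $t$ for the array $m 1_{\Box_z}$.
  If $\tilde x = O(K)$ satisfies~\eqref{eq:back} at times $t, \ldots, t+K$, then by contraction
  \begin{equation}
    \label{eq:loc}
    |\tilde x(t) - \Phi_z(m)|_{(i)} \leq C K \bigl( e^{-\theta K} + (2/3)^K \bigr),
    \qquad \text{which is negligible.}
  \end{equation}

  Let $J_i(x)$ be the $(i,i)$ entry of the operator $\log (1 + \beta M^{-1} DG(x))$ on $\ell^\infty(\bZ)$,
  defined by the power series. This operator is $O(\beta)$ in each norm $|\cdot|_{(i)}$, so its $(i,j)$ entry is
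  $O(\beta e^{-\theta|i-j|})$. Also $|(DG(x) - DG(x'))v|_{(i)} \leq C |x-x'|_{(i)} |v|_\infty$. Hence
  \[
    |J_i(x)| \leq C\beta, \qquad |J_i(x) - J_i(x')| \leq C \beta |x-x'|_{(i)} .
  \]
  The same bounds hold for the corresponding matrix on the ring, which is the periodization of this operator.
  Taking the trace, $\log (\det DT(x) / \det M) = \sum_{i \in \bZ_N} J_i(x)$ up to a negligible error.

  \emph{Step 2: independent digits.} Let $n_* = \lceil 2\beta^{-B} \rceil$. Take $\tilde x(n_*)$ uniform in $[0,1)^N$,
  and take independent $m_z$, $z \in \bZ_N \times [0,n_*)$, with the binomial law $\pi_0 = \mathrm{Bin}(K,1/2)$.
  Solve~\eqref{eq:back} backwards. Then $x(t) = \tilde x(t) \bmod 1$ is an orbit of $T$. Since
  $\tT(x+k) = \tT x + Mk$ for $k \in \bZ^N$, the preimages of $x(t+1)$ correspond bijectively to the classes of
  $m_{(\cdot,t)}$ in $\bZ^N / M\bZ^N$.

  The characters of this group are given by $\eta \in [-\frac12,\frac12)^N$ with $k = M\eta \in \bZ^N$.
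  The corresponding Fourier coefficient of the law of $m_{(\cdot,t)}$ has modulus
  $\prod_j |\cos \pi \eta_j|^K \leq e^{-K|\eta|_2^2} \leq e^{-K|k|_2^2/\Lambda^2}$.
  The sum over $k \neq 0$ is at most $(1 + Ce^{-K/\Lambda^2})^N - 1$, which is negligible.

  So each preimage is chosen with probability $1/\det M$, and $x(0)$ has density
  $\det DT^{n_*} / (\det M)^{n_*}$, both up to negligible \emph{relative} errors.
  Consequently, if we reweight the law of $(m, \tilde x(n_*))$ by
  \[
    h(x(0)) \exp \Bigl( - \sum_{0 \leq t < n_*} \sum_{i \in \bZ_N} J_i(\tilde x(t)) \Bigr)
  \]
  and normalize, then $x(0)$ has density $h$ up to a negligible relative error.

  In this weight, replace $J_i(\tilde x(t))$ by $J_i(\Phi_{(i,t)}(m))$ whenever $t < n_* - K$.
  Also replace the argument of $h$ by the time zero value of the bounded solution for the array $m 1_{\{0 \leq t \leq K\}}$.
  By Step~1 and Definition~\ref{defn:adm}, the logarithm of the weight changes negligibly.
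  Let $\bQ$ be the resulting probability measure. Under $\bQ$, the sequence $x(t)$ is an exact orbit of $T$,
  and the law of $x(0)$ is at negligible total variation distance from $\rho$.

  \emph{Step 3: removing the weight.} Call $z = (i,t)$ a \emph{bulk} site if $K < t < n_* - K$. At a bulk site,
  the conditional law $\pi_z$ of $m_z$ under $\bQ$, given all other variables, is proportional to
  \[
    \pi_0(m_z) \exp \Bigl( - \sum_{w = (j,s) \colon z \in \Box_w} J_j(\Phi_w(m)) \Bigr).
  \]
  This formula involves only sites within distance $2K$ of $z$. It does not depend on $N$ or $\rho$, and it commutes
  with translations and reflection. We use it to define $\pi_z$ at all sites. With $\delta = C\beta K^2$,
  we can write $\pi_z = (1-\delta) \pi_0 + \delta \pi_z'$, where $\pi'_z$ is a probability measure.

  Let $\omega_z$ be a rate one Poisson process on an auxiliary time axis $(-\infty,0]$, whose points are called
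  \emph{updates}. Each update carries three independent marks: a coin which makes it \emph{active} with probability
  $\delta$, a sample from $\pi_0$, and a uniform variable. An inactive update sets $m_z$ equal to its sample.
  An active update reads the sites within distance $2K$, and draws $m_z$ from $\pi'_z$ as the quantile of its
  uniform variable.

  To find the value at $z$ at auxiliary time $0$, look at the last update at $z$. If it is active, look at the
  preceding updates at the sites which it reads, and so on. Along a chain of such references the updates are distinct,
  so their coins are independent. Hence a chain of $K$ active updates occurs with probability at most
  $((4K+1)^2 \delta)^K$, which is negligible. If there is no such chain, let $m_z^*$ be the value found. Otherwise let
  $m^*_z = 0$. Then $m_z^*$ is a function of $\omega$ within distance $2K^2$ of $z$.

  Now start at auxiliary time $-S$ from a sample of $\bQ$ independent of $\omega$, and perform the updates at
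  the bulk sites. The state at time $0$ again has law $\bQ$. If $S$ is large enough, then outside a negligible
  event it agrees with $m^*$ in all rows $4K^2 \leq t \leq n_* - 4K^2$.

  \emph{Step 4: the environment.} Define $b_t(i,i+k)$ as $M_k^{-1} \partial_k g$, evaluated at the coordinates
  $i-r,\ldots,i+r$ of $\Phi_{(i,t)}(m^*)$. This is a local environment, because $K + 2K^2 \leq R$.
  By~\eqref{eq:loc}, outside a negligible event the entries of $A_t$ and of $\Lambda^{-1} DT(x(t))$ agree up to a
  negligible relative error for $4K^2 \leq t \leq \beta^{-B}$. For $t < 4K^2$ they agree up to a factor $1+O(\beta)$.
  All entries are nonnegative, so relative errors multiply. Finally, couple $x(0)$ with $x \sim \rho$ so
  that they are equal outside a negligible event. This proves (a). Here and below, couplings are glued
  together as in \cite[Appendix~A]{K18}.

  \emph{Step 5: the variance.} Let $m_z^\circ$ be the sample from $\pi_0$ carried by the last update at $z$.
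  These variables are independent, and $\bP(m_z^\circ \neq m_z^*) \leq \delta$. Let $\Phi^\circ_z$ be defined as
  $\Phi_z$, with $M$ in place of $\tT$. Then $|\Phi_z - \Phi_z^\circ|_\infty \leq C\beta$. For $z = (i,t)$, the variable
  $\xi_z$ is $\varphi_i(\Phi_z(m^*))$ minus its mean, and
  \[
    \bE \bigl| \varphi_i(\Phi_z(m^*)) - \varphi_i(\Phi_z^\circ(m^\circ)) \bigr| \prec \beta .
  \]
  For the linear map and the Lebesgue measure, the weight in Step~2 equals one. So for sites within distance $2R$
  of each other, the covariances of $\varphi_i(\Phi_z^\circ(m^\circ))$ differ negligibly from those of
  $\varphi_i \circ T_0^t$. At larger distances the $\xi_z$ are independent, and the corresponding part
  of~\eqref{eq:sigma} is negligible. This proves (b).
\end{proof}

From now on we work with this environment.

\subsection{The mean}
\label{sec:mean}

For $\lambda_0$ as in the next lemma, set
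\[
  \lambda = \log \Lambda + \lambda_0, \qquad
  U_{n,s} = e^{-\lambda_0(n-s)} A_{n-1} \cdots A_s, \qquad
  \bU_n(i-j) = \bE \, U_{n,0}(i,j).
\]

\begin{lemma}
  \label{lem:mean}
  There is $\lambda_0 = O(\beta)$, not depending on $N$, such that for all $n \geq 0$,
  \[
    |\bU_n - P^n|_1 \prec \beta^{1/2} \qquad \text{and} \qquad |\bU_n|_\infty \leq C H_n .
  \]
  On $\bZ$, we have $\sum_k \bU_n(k) e^{\theta k} \leq C e^{C\theta^2 n}$ for $|\theta| \leq \beta$.
  The kernel $\bU_n$ on $\bZ_N$ is the periodization of the one on $\bZ$.
\end{lemma}

\begin{proof}
  Write a matrix product as a sum over paths, lifted to $\bZ$. In each row, the weight of one path
  involves only the $\omega_z$ in an interval of length $CR < N$. So its expectation does not depend on $N$.
  This proves the last claim.

  Take $\alpha = C\beta$ such that $A_t = (1-\alpha) P + A'_t$ with $0 \leq A_t' \leq 2\alpha P$ entrywise.
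  Expand $A_{n-1} \cdots A_0$ as a sum over words in two letters: \emph{free} for $(1-\alpha)P$ and
  \emph{marked} for $A'_t$. A \emph{cluster} is a word which starts with a marked letter and ends as soon as
  $2R$ consecutive free letters have appeared. A \emph{unit} is a cluster or a single free letter.
  Read from time $0$, each word splits uniquely into units, possibly followed by an unfinished cluster.

  Marked letters in different units are more than $2R$ apart. So the expectation of a word is the
  convolution of the expectations $\kappa_w$ of its pieces $w$. Each $\kappa_w$ is a nonnegative symmetric
  kernel supported in $[-r|w|, r|w|]$, where $|w|$ is the length of $w$. There are at most $2(2R)^k$ finished or
  unfinished clusters with $k$ marked letters, of which at most $(2R)^{k-1}$ are finished. They satisfy
  $|w| \leq 3Rk$ and $|\kappa_w|_1 \leq (2\alpha)^k$.

  For $|\lambda_0| \leq 1/R$ it follows that
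  \[
    \sum_{\text{units } w} |\kappa_w|_1 \, e^{-\lambda_0|w|} = e^{-\lambda_0} + O(\beta).
  \]
  Choose $\lambda_0 = O(\beta)$ which makes this sum equal to one. Then $e^{-\lambda_0|w|} \kappa_w(k)$ is a probability
  law for a unit $w$ and a displacement $k$. Given $w$, the displacement is symmetric.
  Consider the renewal process with independent steps of this law. Let $V_n(k)$ be the probability that a unit ends at
  time $n$ with total displacement $k$. Then
  \begin{equation}
    \label{eq:renewal}
    \bU_n = V_n + \sum_{w \text{ unfinished}, \ |w| \leq n} e^{-\lambda_0|w|} \kappa_w * V_{n-|w|} .
  \end{equation}
  By the above count, for $|\theta| \leq \beta$,
  \begin{equation}
    \label{eq:clusters}
    \sum_{w} |\kappa_w|_1 \, |w|^2 \, e^{(r|\theta| + |\lambda_0|)|w|} \prec \beta ,
  \end{equation}
  where the sum is over all finished and unfinished clusters.

  Let $n \geq 1$. Among the first $n$ units, let $S_1$ and $S_2$ be the sums of $|w|$ and $|w|^2$ over the clusters.
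  By~\eqref{eq:clusters}, $\bE S_1$, $\bE S_2$ and $\operatorname{Var} S_1$ are all $\prec \beta n$. The probability
  that no unit ends at time $n$ is at most $\bE (|w| - 1) \prec \beta$.

  Suppose that a unit ends at time $n$, and condition on the sequence of units. The displacement then has law
  $P^{n'} * \kappa$, where $n - S_1 \leq n' \leq n$ and $\kappa$ is centered with variance at most $r^2 S_2$.
  By~\eqref{eq:llt},
  \[
    |P^{n'} * \kappa - P^n|_1 \leq |P^{n'} - P^n|_1 + |P^n * \kappa - P^n|_1
    \leq C \sqrt{S_1/n} + C \sqrt{S_2/n} .
  \]
  Thus $|V_n - P^n|_1 \prec \beta^{1/2}$. By Chebyshev's inequality, on $\bZ_N$,
  \[
    |V_n|_\infty \leq C H_n + \bP(S_1 > n/2) \leq C H_n .
  \]
  Next, for one step $\bE e^{\theta k} = \bE \cosh \theta k \in [1, 1 + C\theta^2]$. So the exponential of $\theta$ times
  the total displacement is a submartingale. At most $n$ steps are needed to reach time $n$, and optional stopping gives
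  $\sum_k V_n(k) e^{\theta k} \leq e^{C\theta^2 n}$.

  The three bounds pass from $V_n$ to $\bU_n$ by~\eqref{eq:renewal}, \eqref{eq:clusters} and the inequality
  $H_{n-s} \leq (s+1)^{1/2} H_n$.
\end{proof}

The entries of $e^{-\lambda_0} A_t$ are those of $P$ times $1 + O(\beta)$. So replacing $k \leq 1/\beta$ of the factors
in $U_{n,s}$ by $P$ multiplies each entry by $1 + O(\beta k)$. We call this \emph{freezing}.

\subsection{Influence of one site}
\label{sec:infl}

Fix $s < n$ and a nonnegative deterministic column vector $u$. Let $f$ be a nonnegative row vector, which may
depend on $\omega$ in the rows $t \geq n+R$. Denote
\[
  F = f U_{n,s} u, \qquad f_t = f U_{n,t}, \qquad u_t = U_{t,s} u .
\]
A superscript $z$ means that $\omega_z$ is replaced by an independent copy.

Let $z = (k,t)$ with $s - R \leq t < n+R$. Other sites do not affect $U_{n,s}$.
Put $t_- = \max \{t-R, s\}$ and $t_+ = \min \{t+R+1, n\}$. Then
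\begin{equation}
  \label{eq:infl}
  F - F^z = \sum_{k', j} f_{t_+}(k') \, D_z(k',j) \, u_{t_-}(j),
  \qquad D_z = U_{t_+,t_-} - U^z_{t_+,t_-} .
\end{equation}
The entries of $D_z$ are $O(\beta R)$. They vanish unless $k'$ and $j$ are within $CR$ of $k$, which we
abbreviate to $k', j \sim k$. The vector $f_{t_+}$ depends only on the rows after $t$, and $u_{t_-}$ only on the
rows before $t$.

Order the sites row by row. Let $\cF_z$ be generated by the $\omega_w$ with $w \leq z$, and let
$\Delta_z$ denote the corresponding martingale difference, so that $\Delta_z F = \bE(F - F^z \mid \cF_z)$.
Apply~\eqref{eq:burk} to this filtration, enlarged by $f$. Since $f_{t_+}$ and $u_{t_-}$ are independent,
\begin{equation}
  \label{eq:es}
  \| F - \bE(F \mid f) \|_q^2 \prec \beta^2 \sum_{(k,t)} \sum_{k', j \sim k}
  \| f_{t_+}(k') \|_q^2 \, \| u_{t_-}(j) \|_q^2 .
\end{equation}

\begin{lemma}
  \label{lem:short}
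  Let $\eps > 0$ and $n \leq \beta^{-4+\eps}$. Then
  \[
    \sum\nolimits_i \|U_{n,0}(i,j)\|_q^2 \leq C (n+1)^{-1/2}
    \qquad \text{and} \qquad
    \|U_{n,0}(i,j)\|_q \leq C (n+1)^{-1/2} .
  \]
\end{lemma}

\begin{proof}
  Call the sum $a_n$. By translation invariance, summing over $j$ instead of $i$ gives the same value.
  By Lemma~\ref{lem:mean}, $2|\bU_n|_2^2 \leq C_1 (n+1)^{-1/2}$. Apply~\eqref{eq:es} with $f = \delta_i$ and
  $u = \delta_j$, and sum over $i$:
  \[
    a_n \leq C_1 (n+1)^{-1/2} + C R^C \beta^2 \sum_{-R \leq t < n+R} a_{n-t_+} a_{t_-} .
  \]
  All indices on the right are less than $n$. If $a_k \leq 2C_1 (k+1)^{-1/2}$ for $k < n$, then the last sum is
  $O(R)$. Since $R^C \beta^2 (n+1)^{1/2} \to 0$ uniformly in our range, the first bound follows by induction.

  For the second, split the product in the middle. Then use H\"older's inequality, the Cauchy-Schwarz inequality in
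  the intermediate index, and the first bound with $2q$ in place of $q$.
\end{proof}

\subsection{The white noise}

Let $\ell = \lceil \beta^{-1/8} \rceil$. Partition time into intervals of length $\ell$, and $\bZ_N$ into intervals
with lengths in $[\ell, 2\ell]$. Their products are called \emph{cells}. For a cell $Q$, let $Q^\circ$ consist of the
sites at distance more than $R$ from its complement. Set $\zeta_Q = \sum_{z \in Q^\circ} \xi_z$.
This is a function of $\omega|_Q$.

\begin{lemma}
  \label{lem:noise}
  One can couple $\omega|_Q$ with a centered Gaussian variable $W_Q$ of variance $|Q|$ so that
  $\|\zeta_Q - \sigma W_Q\|_q \prec \ell^{7/8}$ for every $q$.
\end{lemma}

\begin{proof}
  For $S \subset Q$ we have $\|\sum_{z \in S} \xi_z\|_q \prec |S|^{1/2}$, because $S$ splits into $(2R+1)^2$ sets on
  each of which the $\xi_z$ are independent.

  Cut $Q^\circ$ into $O(\ell^{1/2})$ horizontal strips of height $\lfloor \ell^{1/2} \rfloor$, separated by $2R$ rows.
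  The sums $Y_a$ over the strips are independent and centered, with $\|Y_a\|_q \prec \ell^{3/4}$. The remaining
  $O(R\ell^{3/2})$ sites contribute $\prec \ell^{3/4}$ in $L^q$.

  By Sakhanenko's theorem~\cite{S85}, a sum of independent centered variables $Y_a$ can be coupled with a centered Gaussian
  variable of the same variance at $L^q$ distance at most $C (\sum_a \|Y_a\|_q^q)^{1/q}$. As $q \geq 4$,
  this is $\prec \ell^{7/8}$. By Proposition~\ref{prop:coding}(b),
  $|\operatorname{Var} \zeta_Q - \sigma^2 |Q|| \prec \ell + \beta\ell^2$. So the standard deviation of $\sum_a Y_a$
  differs from $\sigma |Q|^{1/2}$ by $\prec \ell^{3/4}$.

  This gives a suitable coupling for each $q$. On the real line the quantile coupling is optimal for all $q$ at once,
  and we use it.
\end{proof}

Do this independently in all cells. Identify each cell with a rectangle in $(\bR/N\bZ) \times \bR$ in the obvious way.
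Independently in each rectangle, sample a white noise conditioned to have integral $W_Q$. This defines a white noise
$W$ on $(\bR/N\bZ) \times \bR$. The pairs $(\omega|_Q, W|_Q)$ are independent for different cells.

Let $Z_{t,s}$ be the propagator of $\partial_t Z = \frac{\nu}{2} \partial_y^2 Z + \beta\sigma Z \dot W$. By scaling,
\begin{equation}
  \label{eq:scale}
  Z_{t,s}(y,y') = \beta^2 \cZ_{\beta^4 t, \beta^4 s}(\beta^2 y, \beta^2 y'),
\end{equation}
where $\cZ$ is the propagator of~\eqref{eq:she} on $\bR/L\bZ$, driven by the rescaled white noise.
This is the coupling in Theorem~\ref{thm:main}.

\subsection{Slowly varying initial vectors}
\label{sec:smooth}

\begin{proposition}
  \label{prop:smooth}
  Let $u \colon \bR/N\bZ \to [0,1]$ be $\beta$-Lipschitz. Fix $s \in \bZ$, and let $u_n = U_{n,s} (u|_{\bZ_N})$ and
  $v_t = Z_{t,s} u$. Then for $0 \leq n - s \leq B\beta^{-4}$ and all $i$,
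  \[
    \| u_n(i) - v_n(i) \|_q \prec \beta^{1/64} .
  \]
\end{proposition}

\begin{proof}
  Fix $n$ and $i$, and let $\cN = \sup \{ \|u_t(k)\|_q \colon s \leq t \leq n, \ k \in \bZ_N \}$, which is finite.
  For each cell $Q$ choose a site $(k_Q,t_Q)$ in its first row. Call $Q$ \emph{inner} if
  $s + \beta^{-1} \leq t_Q \leq n - \beta^{-1}$. Sums over $Q$ below are over inner cells. Denote
  \[
    p_Q = p_{n-t_Q}(i - k_Q), \qquad u_Q = u_{t_Q - R}(k_Q), \qquad v_Q = v_{t_Q-R}(k_Q) .
  \]
  Note that $u_Q$ and $v_Q$ are determined by the cells before time $t_Q$.

  If $(y,t)$ is within $C\ell$ of an inner cell $Q$, then $n - t \geq \beta^{-1}/2$, and so
  \begin{equation}
    \label{eq:pfreeze}
    |p_{n-t}(i-y) - p_Q| \leq C \ell \beta^{1/2} \, p_{2(n-t)}(i-y) .
  \end{equation}
  In particular, the sum of $p_Q^2$ over the sites of row $t$ is at most $C H_{n-t}$, and
  \begin{equation}
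    \label{eq:psum}
    \beta^2 \sum\nolimits_Q |Q| \, p_Q^2 \leq C .
  \end{equation}

  \emph{Step 1: a discrete mild equation.} Let $\cM = \beta \sum_Q p_Q u_Q \zeta_Q$. We claim that
  \begin{equation}
    \label{eq:mild}
    \| u_n(i) - \bE u_n(i) - \cM \|_q \prec \beta^{1/16} \cN .
  \end{equation}
  We compare martingale differences site by site. If $z$ lies in an inner cell $Q$, then
  $\Delta_z \cM = \beta p_Q u_Q \Delta_z \zeta_Q$. Otherwise $\Delta_z \cM = 0$. For $u_n(i)$ we use~\eqref{eq:infl}
  with $f = \delta_i$.

  For every $z = (k,t)$, \eqref{eq:infl} gives
  $\|\Delta_z u_n(i)\|_q \prec \beta \cN \sum_{k' \sim k} \bU_{n-t_+}(i-k')$. So each row contributes
  $\prec \beta^2 \cN^2$ to the sum of squares in~\eqref{eq:burk}. Only $O(\beta^{-1})$ relevant rows lie outside the inner
  cells, and together they contribute $\prec \beta \cN^2$.

  Now let $z = (k,t)$ lie in an inner cell $Q$. By freezing,
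  \[
    f_{t_+} = (1 + O(\beta R)) \, \delta_i U_{n,t_+ + 2R} P^{2R} \qquad \text{entrywise.}
  \]
  The matrix $U_{n,t_+ + 2R}$ depends only on the rows after $t + 2R$. So it is independent of $\cF_z$ and $D_z$ jointly.
  With $\gamma_t(k') = (\bU_{n-t_+-2R} * P^{2R})(i-k')$, we obtain
  \begin{equation}
    \label{eq:incr}
    \Delta_z u_n(i) = \sum_{k', j \sim k} \gamma_t(k') \, u_{t-R}(j)
    \Bigl( \bE \bigl( D_z(k',j) \mid \cF_z \bigr) + O(\beta^2 R^2) \Bigr).
  \end{equation}
  We treat the three factors in turn.

  First, let $\eta_z = \max_{k' \sim k} |\gamma_t(k') - p_Q|$. By Lemma~\ref{lem:mean} and~\eqref{eq:llt},
  the difference $\gamma_t - p_{n-t}(i - \cdot)$ is $\prec \beta^{1/2}$ in $\ell^1$ and $O(H_{n-t})$ in $\ell^\infty$.
  With~\eqref{eq:pfreeze}, this gives $\sum_k \eta_{(k,t)}^2 \prec \beta^{1/2} H_{n-t}$.

  Second, express both $u_{t-R}(j)$ and $u_Q$ through the vector at time $t_Q - \lfloor \beta^{-1/2} \rfloor$,
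  and freeze all the factors in between. By~\eqref{eq:llt},
  \[
    \| u_{t-R}(j) - u_Q \|_q \leq C (\beta^{1/2} + \ell \beta^{1/4}) \cN \leq C \beta^{1/8} \cN .
  \]

  Third, $D_z = \sum_{t_- \leq t' < t_+} U_{t_+,t'+1} \, e^{-\lambda_0} (A_{t'} - A^z_{t'}) \, U^z_{t',t_-}$.
  The row and column sums of the outer factors are $1 + O(\beta R)$. Therefore
  \[
    \sum_{k',j} D_z(k',j) = \beta \sum_w (\xi_w - \xi_w^z) + O(\beta^2 R^C).
  \]
  If $z$ is at distance more than $2R$ from the complement of $Q$, then the sum over $w$ equals $\zeta_Q - \zeta_Q^z$.

  For such $z$, substituting these three estimates into~\eqref{eq:incr} yields
  \[
    \| \Delta_z u_n(i) - \Delta_z \cM \|_q \prec \beta \cN \bigl( \eta_z + \beta^{1/8} p_Q \bigr).
  \]
  The other sites form a fraction $O(R/\ell)$ of $Q$. For them the same bound holds without the factor $\beta^{1/8}$.
  By~\eqref{eq:psum}, the sum of squares over all sites is
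  $\prec (\beta + \beta^{1/2} + \beta^{1/4} + \ell^{-1}) \cN^2$. Now~\eqref{eq:mild} follows from~\eqref{eq:burk}.

  \emph{Step 2: the same equation for $u$ and $v$.} By Lemma~\ref{lem:mean},
  $|\bE u_n(i) - P^{n-s} u(i)| \prec \beta^{1/2}$. By the $L^1$ form of the Berry-Esseen theorem, the laws $P^{n-s}$ and
  $p_{n-s}(y) \, dy$ are at bounded Wasserstein distance. So $|P^{n-s} u(i) - p_{n-s} * u(i)| \leq C\beta$.

  Next, replace $\zeta_Q$ by $\sigma W_Q$ in $\cM$. The error is a martingale indexed by the cells in order of time.
  By~\eqref{eq:burk}, Lemma~\ref{lem:noise} and~\eqref{eq:psum}, its norm is $\prec \ell^{-1/8} \cN$. Hence
  \begin{equation}
    \label{eq:mildu}
    \Bigl\| u_n(i) - p_{n-s} * u(i) - \beta\sigma \sum\nolimits_Q p_Q u_Q W_Q \Bigr\|_q \prec \beta^{1/64} \cN .
  \end{equation}

  On the other hand,
  $v_n(i) = p_{n-s} * u(i) + \beta\sigma \int_s^n \int p_{n-t}(i-y) v_t(y) \, W(dy \, dt)$.
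  By \ref{F:reg} and scaling, $\|v_t(y)\|_q \leq C$, and $\|v_t(y) - v_Q\|_q \leq C\beta\ell$ on an inner cell $Q$.
  The times outside inner cells contribute $O(\beta^{3/4})$ to the integral in $L^q$.
  Using~\eqref{eq:pfreeze}, \eqref{eq:psum} and Burkholder's inequality,
  \begin{equation}
    \label{eq:mildv}
    \Bigl\| v_n(i) - p_{n-s} * u(i) - \beta\sigma \sum\nolimits_Q p_Q v_Q W_Q \Bigr\|_q \leq C \beta^{3/8} .
  \end{equation}

  \emph{Step 3: Gronwall's argument.} For $a \geq 1$ let
  \[
    E = \sup \bigl\{ e^{-a\beta^4(n-s)} \|u_n(i) - v_n(i)\|_q^2 \colon 0 \leq n-s \leq B\beta^{-4}, \ i \in \bZ_N \bigr\} < \infty .
  \]
  Then $\cN^2 \leq C + 2 e^{a\beta^4(n-s)} E$. Subtract~\eqref{eq:mildv} from~\eqref{eq:mildu}, and apply~\eqref{eq:burk}
  to $\beta \sigma \sum_Q p_Q (u_Q - v_Q) W_Q$. No power of $R$ appears in this term, because $\|W_Q\|_q^2 \leq C|Q|$. We get
  \[
    E \leq C R^C \beta^{1/32} (1 + E) + C E \beta^2 \sum_{k \geq 1} H_k e^{-a\beta^4 k}
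    \leq C R^C \beta^{1/32} (1+E) + C a^{-1/2} E ,
  \]
  with $C$ independent of $a$. Fixing $a$ large, we conclude that $E \prec \beta^{1/32}$.
\end{proof}

\subsection{Matrix entries}
\label{sec:end}

\begin{proposition}
  \label{prop:entries}
  If $B^{-1} \leq \beta^4 (n-s) \leq B$, then
  $\|U_{n,s}(i,j) - Z_{n,s}(i,j)\|_q \leq C \beta^{2 + 1/250}$ for all $i,j$.
\end{proposition}

\begin{proof}
  We begin with a rough bound. Let $\eps > 0$ be small, $k_0 = \lfloor \beta^{-4+\eps} \rfloor$ and
  $k_0 \leq n-t \leq B\beta^{-4}$. Then
  \[
    U_{n,t}(i,j) \leq (U_{n,t+k_0} 1)(i) \cdot \max_k U_{t+k_0,t}(k,j) .
  \]
  All moments of the first factor are bounded, by Proposition~\ref{prop:smooth}. The maximum has $O(k_0)$ nonzero terms,
  to which we apply Lemma~\ref{lem:short} with a large exponent. Thus
  \begin{equation}
    \label{eq:rough}
    \|U_{n,t}(i,j)\|_q \leq C \beta^{2-\eps} .
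  \end{equation}

  Let $\tau = \lfloor \beta^{-4+1/50} \rfloor$ and $f = \delta_i U_{n,s+\tau+2R} P^{2R}$. By freezing,
  $f = (1+O(\beta R)) \, \delta_i U_{n,s+\tau}$ entrywise. So $U_{n,s}(i,j) = (1+O(\beta R)) F$, where
  $F = f U_{s+\tau,s} \delta_j$.

  Apply~\eqref{eq:es} on the time interval $[s,s+\tau]$. We have $f_t \leq 2 \delta_i U_{n,t}$, so
  by~\eqref{eq:rough} and Lemma~\ref{lem:short},
  \[
    \| F - f \bU_\tau \delta_j \|_q \prec \beta \cdot \beta^{2-\eps} \tau^{1/4} \leq \beta^{2 - \eps + 1/200} .
  \]
  Since $|\bU_\tau - p_\tau|_1 \prec \beta^{1/2}$, another use of~\eqref{eq:rough} gives
  \begin{equation}
    \label{eq:e1}
    \bigl\| U_{n,s}(i,j) - \bigl( U_{n,s+\tau} \, p_\tau(\cdot - j) \bigr)(i) \bigr\|_q \prec \beta^{2-\eps+1/200} .
  \end{equation}

  By time reversal, $Z_{n,t}(i,\cdot)$ solves the stochastic heat equation backwards in $t$. For $t \in [s,s+\tau]$
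  its values are $O(\beta^2)$ in $L^q$, by \ref{F:reg} and~\eqref{eq:scale}. The mild form of the backward equation gives
  \begin{equation}
    \label{eq:e2}
    \bigl\| Z_{n,s}(i,j) - \bigl( Z_{n,s+\tau} \, p_\tau(\cdot - j) \bigr)(i) \bigr\|_q
    \leq C \beta \cdot \beta^2 \tau^{1/4} \leq C \beta^{2+1/200} .
  \end{equation}

  Finally, Proposition~\ref{prop:smooth} applies to $u = p_\tau(\cdot - j)/p_\tau(0)$, and
  $p_\tau(0) \leq C\beta^{2-1/100}$. So the subtracted terms in~\eqref{eq:e1} and~\eqref{eq:e2} differ
  by $\prec \beta^{2 - 1/100 + 1/64} \leq \beta^{2+1/200}$ in $L^q$. Take $\eps < 1/1000$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Glue the coupling of Proposition~\ref{prop:coding} to the coupling of $\omega$ with $W$.
  Let $d_0 = \log^{3/4}(1/\beta)$. Then $e^{Bd_0} = \beta^{-o(1)}$, while $e^{-d_0^2/C}$ is negligible.
  There are polynomially many choices of $n$, $s$ and $i = \lfloor y/\beta^2 \rfloor$, so we may fix them.

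  Suppose that $d(y,y') \leq d_0$. Proposition~\ref{prop:entries} holds for every $q$ with the same exponent. So by
  Markov's inequality, outside a negligible event, $|U_{n,s}(i,j) - Z_{n,s}(i,j)| \leq \beta^{2+1/260}$ for all the relevant
  $j$. By \ref{F:reg} we may also assume that the $C^{1/4}$ norm of $\cZ_{\beta^4 n,\beta^4 s}$ on the relevant
  unit squares is at most $\beta^{-1/10}$. Then Proposition~\ref{prop:coding} and~\eqref{eq:scale} give
  \[
    |X_{n,s} - \cZ_{\beta^4 n, \beta^4 s}|(y,y') \leq C \beta^{1/260} \leq \beta^{1/300} e^{-Bd_0} .
  \]

  Suppose that $d(y,y') > d_0$. Apply the exponential bound of Lemma~\ref{lem:mean} with
  $\theta = \pm \beta^2 (B + d_0/C)$, where $C$ is large. It shows that
  \[
    \bE \sum_{j} U_{n,s}(i,j) \, e^{B d(\beta^2 i, \beta^2 j)} \, 1_{d(\beta^2 i, \beta^2 j) > d_0 - 1}
  \]
  is negligible. So outside a negligible event, $X_{n,s}(y,y') \leq \beta e^{-Bd(y,y')}$ for all such $y'$.
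  The same holds for $\cZ_{\beta^4 n,\beta^4 s}$, by \ref{F:reg} summed over unit squares.
\end{proof}

\appendix

\section{The stochastic heat equation}
\label{app:she}

We list the known properties of the propagator $\cZ$ of~\eqref{eq:she} on $\bR/L\bZ$, $L \in (0,\infty]$,
which are used above. In the references they are mostly stated for $\nu = \sigma = 1$. The general case follows by
measuring space in units of $\nu/\sigma^2$ and time in units of $\nu/\sigma^4$.

\begin{enumerate}[label=(F\arabic*)]
  \item\label{F:basic} (Basic properties \cite{W86,AJRS22,GK21}.)
    The propagator is continuous and positive, $\cZ_{t,s} = \cZ_{t,t'} \cZ_{t',s}$ for $s < t' < t$, and its mean is the heat kernel.
    Its law is invariant under translations, under reflection, and under time reversal combined with transposition.

  \item\label{F:reg} (Moments and regularity \cite{W86,AJRS22,GK21}.)
    The following bounds are uniform in $L \geq 1/B$. If $1/(2B) \leq t-s \leq B$, then the $C^{1/4}$ norm of $\cZ_{t,s}$ on
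    the unit square centered at $(y,y')$ is at most $C e^{-d(y,y')^2/C}$ in $L^q$.
    If $0 \leq u \leq 1$ is $a$-Lipschitz and $v_t = \cZ_{t,0} u$, then for $t,t' \leq B$,
    \[
      \|v_t(y)\|_q \leq C, \qquad \|v_t(y) - v_{t'}(y')\|_q \leq C (\varrho^{1/2} + a\varrho),
      \qquad \varrho = d(y,y') + |t-t'|^{1/2} .
    \]

  \item\label{F:neg} (Negative moments \cite{MN08,AJRS22,GK21}.)
    For fixed $L < \infty$, each moment of $1/\inf \cZ_{t,0}$ is bounded over $t \in [1,3]$.
    For $L = \infty$ the same holds with the infimum over a fixed compact set.

  \item\label{F:circle} (Long times on the circle \cite{GK21}, \cite[Section~2]{GK24}.)
    Fix $L < \infty$. For a probability measure $\pi$ let $h_t^\pi(y) = \log (\cZ_{t,0}\pi(y) / \cZ_{t,0}\pi(0))$.
    As $t \to \infty$, $\sup_{\pi,\pi'} \sup_y |h_t^\pi(y) - h_t^{\pi'}(y)| \to 0$ in probability, and $h_t^\pi$ converges in
    distribution to $\sigma\nu^{-1/2}$ times a Brownian bridge on $[0,L]$. Moreover,
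    \[
      \frac1t \, \bE \log \int \cZ_{t,0}(y,0) \, dy \to - \frac{\sigma^2}{2L} - \frac{\sigma^4}{24\nu} .
    \]
    The integral can be replaced by $\sup \cZ_{t,0}$ or by $\inf \cZ_{t,0}$. Indeed, their ratio is at most the product of the
    corresponding ratios over $[0,1]$ and $[t-1,t]$.

  \item\label{F:line} (The line.) Let $L = \infty$.
    \begin{itemize}
      \item Total positivity~\cite{AJRS22}: if $y_1 < y_2$ and $y_1' < y_2'$, then
        \[
          \cZ_{t,s}(y_1,y_1') \, \cZ_{t,s}(y_2,y_2') \geq \cZ_{t,s}(y_1,y_2') \, \cZ_{t,s}(y_2,y_1') .
        \]
        Hence $\cZ_{t,s}$ preserves monotonicity of the ratio of two positive functions.
      \item The law of $\cZ_{t,0}(y,0) / \bE \cZ_{t,0}(y,0)$ does not depend on $y$ \cite{ACQ11}.
      \item If $\log u$ is an independent two-sided Brownian motion with variance $\sigma^2/\nu$ and any drift, then the
        increments of $\log \cZ_{t,0} u$ have the same law as those of $\log u$ \cite{BG97,FQ15}.
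      \item With $\vartheta = \sigma^4 t/\nu$, the variable $(\vartheta/2)^{-1/3} (\log \cZ_{t,0}(0,0) + \vartheta/24)$ converges in
        distribution to the GUE Tracy-Widom law as $t \to \infty$ \cite{ACQ11}.
    \end{itemize}
\end{enumerate}

\end{document}
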